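\documentclass[a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Uniform bounds and precompactness for homogeneous Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
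\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{inttheorem}{\sc Theorem}
\renewcommand{\theinttheorem}{\Alph{inttheorem}}
\newtheorem{intcorollary}[inttheorem]{\sc Corollary}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We show that an invariant metric with $\Ric(g)=g$ on an $n$-dimensional homogeneous space of a compact semisimple Lie group is comparable to the standard metric, with explicit constants depending only on $n$. The lower bound is polynomial in $n$, and so is the upper bound if the group is simple. This yields precompactness for arbitrary varying isotropy groups, in particular for all homogeneous torus bundles over a common base. We also exhibit a family of circle bundles in which Einstein metrics exist for one open set of slopes and do not exist for another.
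\end{abstract}
\maketitle

\section{Introduction}
An Einstein metric is a Riemannian metric whose Ricci tensor is a constant multiple of the metric. On a compact homogeneous space, the invariant Einstein metrics of unit volume are the critical points of the scalar curvature, and the general existence theorems of \cite{WZ86,BWZ04,Boh04} rest on this description. B\"ohm, Wang and Ziller \cite{BWZ04} proved that on a \emph{fixed} space this functional satisfies the Palais--Smale condition at positive levels, and that the invariant Einstein metrics of unit volume form a compact set. Their proof uses Cheeger--Colding theory and is not effective. Graev \cite{Gra12} proved the compactness algebraically when the isotropy summands are pairwise inequivalent.\smallskip

A single dimension may contain infinitely many simply connected homogeneous spaces, because the centre of the isotropy group can be embedded with different slopes. Let $\sH\subsetneq\sG$ be compact, connected and semisimple, and let $\sA$ be a maximal torus of $\mathsf N_\sG(\sH)/\sH$, with Lie algebra $\af$. As $\tilde\sA$ runs through the subtori of $\sA$ of a given dimension, the spaces $\sG/\sH\tilde\sA$ form a family of torus bundles over $\sG/\sH\sA$. The Aloff--Wallach spaces are the classical example. These families are the main obstacle in \cite[Problem~1]{BK23}, which asks to reduce the existence question in each dimension to a finite problem.\smallskip

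Krishnan, Wolff and Zarei \cite{KWZ26} recently proved precompactness for Einstein metrics along such a family, provided that the metrics are also right $\sA$-invariant. A space on which this invariance is automatic is said to be of \emph{submersion type}, and they show that generic members of a family are of this type. Their argument uses the gap theorem \cite{BLS19} and results on collapse with bounded curvature \cite{Ped19,KPS26}. Here we remove the invariance assumption, allow arbitrary isotropy groups, and make all constants explicit.\smallskip

We work in the following setting. Let $\sG$ be compact, connected and semisimple, and let $Q$ be the negative of the Killing form of $\g$. Let $\kk\subsetneq\g$ be any subalgebra. If the corresponding subgroup $\sK$ is not closed, then $\sG/\sK$ is understood as a locally homogeneous space. We write an invariant metric as $g=Q(P\cdot,\cdot)$ on $\m=\kk^\perp$, and extend $P$ by zero on $\kk$.

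\begin{inttheorem}\label{thm:compact}
Let $(\sG/\sK_i,g_i)_{i\in\mathbb N}$ be (locally) homogeneous spaces of the same dimension with $\Ric(g_i)=g_i$. Along a subsequence, $\kk_i\to\kk_\infty$ in the Grassmannian of $\g$ and $P_i\to P_\infty$ in $\End(\g)$, where $P_\infty$ defines an invariant metric on $\sG/\sK_\infty$ with $\Ric(g_\infty)=g_\infty$.
\end{inttheorem}

If $\sK_i=\sH\tilde\sA_i$, then $\sK_\infty=\sH\tilde\sA_\infty$. Thus the main theorem of \cite{KWZ26} holds for all members of a family and all invariant Einstein metrics on them. Moreover, every homogeneous Einstein $n$-manifold with positive Einstein constant has a transitive compact semisimple group of isometries, and only finitely many Lie algebras occur for each $n$. Hence Theorem~\ref{thm:compact} applies, after passing to a subsequence, to every sequence of such manifolds. It follows from an estimate that needs only pinched Ricci curvature.

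\begin{inttheorem}\label{thm:bounds}
Let $g$ be an invariant metric on an $n$-dimensional (locally) homogeneous space $\sG/\sK$ with $g\le\Ric(g)\le\Lambda g$. Then, on $\m$,
\[
(2n\Lambda)^{-124}\,Q\;\le\; g\;\le\;(2n\Lambda)^{600n}\,Q .
\]
If $\sG$ is simple, then also $g\le(2n\Lambda)^{600\Lambda}\,Q$.
\end{inttheorem}

Up to the value of the exponent, the lower bound has the right dependence on $n$. Indeed, the K\"ahler--Einstein metric on $\SU(m)/\mathsf T^{m-1}$ with $\Ric(g)=g$ has the eigenvalue $1/m$, while $n=m(m-1)$. For Einstein metrics and simple $\sG$ both bounds are polynomial. We have not been able to decide whether the upper bound is polynomial for all semisimple $\sG$, and we have not optimized the exponents. For one particular sequence of quotients of $\mathsf{PU}(2^k)$, sharper explicit bounds are due to Fang \cite{Fan26}.\smallskip

The estimate that prevents collapse uses only linear algebra and elementary inequalities. It therefore gives the algebraic proof of the Palais--Smale condition requested in \cite[Problem~9]{BK23}. The statement below is due to \cite{BWZ04}; only the proof is new.

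\begin{intcorollary}\label{cor:PS}
On a compact homogeneous space with finite fundamental group, let $g_i$ be invariant metrics of unit volume. Suppose that their scalar curvatures converge to a positive number and that the norms of their traceless Ricci tensors tend to zero. Then a subsequence converges.
\end{intcorollary}

The question motivating \cite{KWZ26} is whether the existence of an Einstein metric is a property of the family rather than of the individual torus bundle. Non-generic members can behave differently from generic ones \cite{Boh05}, but this leaves open whether the members of submersion type all behave alike. They do not. Let
\begin{equation}\label{eq:family}
M_{p,q}=\big(\SU(5)\times\SU(2)\big)\big/\big(\SO(3)\times\SU(2)\big)\mathsf S^1_{p,q}
\end{equation}
for coprime integers $p,q$. Here $\SO(3)\times\SU(2)$ is block diagonal in $\SU(5)$, and the circle is generated by $pZ_1+qZ_2$, where $Z_1=\mathrm i\diag(2,2,2,-3,-3)$ lies in the first factor and $Z_2=\mathrm i\diag(1,-1)$ in the second. These are simply connected $20$-dimensional circle bundles over a common base.

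\begin{inttheorem}\label{thm:slope}
The space $M_{p,q}$ is of submersion type whenever $q\ne0$. There is a constant $0<\sigma<\infty$ such that $M_{p,q}$ admits an invariant Einstein metric if and only if $|q|\le\sigma|p|$.
\end{inttheorem}

The constant is given by \eqref{eq:R}; numerically $\sigma\approx6.77$. So the existence question cannot be settled by testing one generic member of each family. The following weaker form of finiteness does hold.

\begin{intcorollary}\label{cor:semialg}
For each $d$, the set of $\tilde\af\in\Gr_d(\af)$ for which $\sG/\sH\tilde\sA$ admits an invariant Einstein metric is compact and semialgebraic. In particular, non-existence is an open condition on the slope.
\end{intcorollary}

Let us describe the proof of Theorem~\ref{thm:bounds}. We take the trace of the Ricci endomorphism against $f(P)$, where $f(s)=s^{1/4}$ for small $s$ and $f$ grows logarithmically for large $s$. The upper Ricci bound then forces short eigenvectors of $P$ to commute approximately. A commutator inequality shows that the bracket constants among such vectors are smaller still. If the smallest eigenvalue were tiny, they would be too small to produce Ricci curvature $1$ in the shortest direction. This inequality is of \L ojasiewicz type; non-effective inequalities of that type control toral directions in \cite{Boh04,BK23}.\smallskip

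For the upper bound we follow \cite{KWZ26} in passing to the base of a torus bundle and estimating the fibre by the vertical Ricci curvature. We choose the torus so that it preserves every invariant metric and so that the base has a universal lower $Q$-volume bound. For simple $\sG$, the Lichnerowicz estimate shows in addition that one large eigenvalue forces many others. Related devices appear in \cite{Fan26} for the family studied there: a trace of the Ricci endomorphism against $P$, the equation at the smallest eigenvalue, a spectral gap applied to $\log P$, and volume comparison.\smallskip

Section~\ref{sec:background} fixes notation. Section~\ref{sec:bundle} constructs the torus bundle. Section~\ref{sec:estimates} contains the estimates and the proofs of Theorems~\ref{thm:compact} and~\ref{thm:bounds} and of both corollaries. Theorem~\ref{thm:slope} is proved in Section~\ref{sec:slope}.

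\section{Background on invariant metrics}\label{sec:background}
Let $\g=\kk\oplus\m$ and $Q$ be as above, and put $N=\dim\g$ and $n=\dim\m$. We write $|\cdot|$ for the $Q$-norm and $\|\cdot\|$ for the Hilbert--Schmidt norm, so that $\|\ad X\|=|X|$. An invariant metric is given by a $Q$-symmetric positive semidefinite $P\in\End(\g)$ that has kernel $\kk$ and commutes with $\ad\kk$. For non-closed $\sK$ it lives on the local factor space (see \cite[Prop.~6.1]{Ped20}), where the usual curvature formulae hold.\smallskip

We have $n\ge2$, since a one-dimensional $\m$ would be central in $\g$. The kernel of the action of $\kk$ on $\m$ is an ideal of $\g$, and removing it changes neither $Q|_\m$ nor the geometry. In proving estimates we may therefore assume that $\kk$ embeds in $\mathfrak{so}(\m)$, so that
\[
N\le n(n+1)/2\le n^2 .
\]
Let $e_1,\dots,e_n$ be a $Q$-orthonormal basis of $\m$ with $Pe_i=x_ie_i$ and $0<x_1\le\dots\le x_n$. Set
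\[
c_{ijk}=Q([e_i,e_j],e_k),\qquad \kappa_i=\sum_j|[e_i,e_j]_\kk|^2 .
\]
The constants $c_{ijk}$ are alternating. By invariance of $Q$, the number $\kappa_i$ is also the sum of $|[Z,e_i]|^2$ over an orthonormal basis of $\kk$. Since $\ad\kk$ preserves the eigenspaces of $P$, we have $[e_i,e_j]_\kk=0$ unless $x_i=x_j$. From $\|\ad e_i\|=1$ we get
\begin{equation}\label{eq:killing}
2\kappa_i+\sum_{j,k}c_{ijk}^2=1,\qquad\text{and hence}\qquad \sum_{i<j<k}c_{ijk}^2\le\frac n6 .
\end{equation}
By \cite[(7.38)]{Bes08}, for $X\in\m$,
\begin{equation}\label{eq:besse}
\Ric(X,X)=\frac12|X|^2-\frac12\sum_j\frac{|[X,e_j]_\m|_g^2}{x_j}+\frac14\sum_{j,k}\frac{Q([e_j,e_k],PX)^2}{x_jx_k}.
\end{equation}
Take $X=e_i$, insert \eqref{eq:killing} and symmetrize in $j,k$. For $r_i:=\Ric(e_i,e_i)/x_i$ this gives
\begin{equation}\label{eq:ricci}
r_i=\frac{\kappa_i}{x_i}+\frac14\sum_{j,k}c_{ijk}^2\,\rho(x_i;x_j,x_k),\qquad \rho(x;y,z):=\frac{x^2-(y-z)^2}{xyz}.
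\end{equation}
In particular $r_n>0$, so every invariant Einstein metric can be scaled to have Einstein constant $1$. Also $r_1\le1/(2x_1)$, so that
\begin{equation}\label{eq:half}
\Ric(g)\ge g\quad\Longrightarrow\quad x_1\le\tfrac12 .
\end{equation}
We call $g$ \emph{$\Lambda$-pinched} if $g\le\Ric(g)\le\Lambda g$, and we then write $D:=2n\Lambda\ge4$.\smallskip

We use the following classical facts about a closed connected Riemannian manifold of dimension $b\ge2$ (see \cite{Cha06,GHL04}). Here $S^b$ denotes the unit sphere.
\begin{itemize}
\item If the Ricci curvature is at least $1$, then the volume is at most $(b-1)^{b/2}\vol(S^b)$ (Bishop), and the first non-zero eigenvalue of the Laplacian exceeds $1$ (Lichnerowicz).
\item If $\sec\le1$ and all geodesic loops at some point have length at least $\pi$, then the injectivity radius at that point is at least $\pi/2$ (Klingenberg), and the volume is at least $\frac12\vol(S^b)$ (G\"unther).
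\end{itemize}

\section{A canonical torus bundle}\label{sec:bundle}
In this section we associate with $\sG/\sK$ a torus bundle for which every invariant metric is a submersion metric. We then use it to bound $x_n$ in terms of $x_1$.

\subsection{The base and its volume}
Let $\cC\subseteq\End(\g)$ be the set of endomorphisms commuting with $\ad\kk$, and define the closed subgroup
\[
\sL=\{a\in\sG \mid \Ad(a)\text{ commutes with every element of }\cC\}.
\]
Its Lie algebra contains $\kk$, so we can write $\lf=\kk\oplus\tf$ with $\tf\subseteq\m$. Put $\n=\lf^\perp$ and $b=\dim\n$, and let $\m_0=\{X\in\m\mid[\kk,X]=0\}$.

\begin{lemma}\label{lem:toral}
We have $\tf\subseteq\m_0$ and $[\tf,\m_0]=0$. In particular, $\tf$ is abelian and $b\ge2$.
\end{lemma}
\begin{proof}
Let $X\in\tf$. The orthogonal projection onto $\kk$ belongs to $\cC$, so $[X,\kk]\subseteq\kk\cap\m=0$. If $Y\in\m_0$, then $\ad Y\in\cC$, so $\ad[X,Y]=0$ and $[X,Y]=0$. Finally, $\lf=\g$ would make $\tf=\m$ central. Hence $\lf$ is a proper subalgebra, and it has codimension at least $2$.
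\end{proof}

The $Q$-volume of $\sG/\sK$ can be arbitrarily small along a family of torus bundles. This does not happen for $\sG/\sL$.

\begin{lemma}\label{lem:volume}
We have $\vol_Q(\sG/\sL)\ge\frac12\vol(S^b)$.
\end{lemma}
\begin{proof}
The non-zero eigenvalues of $\ad X$ come in pairs $\pm\mathrm i\lambda$, so they have modulus at most $|X|/\sqrt2$. For orthonormal $X,Y\in\n$, the normal metric therefore has
\[
\sec(X,Y)=|[X,Y]_\lf|^2+\tfrac14|[X,Y]_\n|^2\le1 .
\]
Its geodesics through the origin are the curves $\exp(sX)\sL$ with $X\in\n$. Suppose that $\exp X\in\sL$ and $|X|\le\pi$. The operator $v\mapsto[\ad X,v]$ on $\End(\g)$ is skew-symmetric, with eigenvalues of modulus at most $\sqrt2\pi<2\pi$. Its kernel thus equals the fixed space of its exponential, which contains $\cC$. Hence $X\in\lf\cap\n=0$. So all geodesic loops at the origin are longer than $\pi$, and the results of Klingenberg and G\"unther apply.
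\end{proof}

\subsection{Invariant metrics on the bundle}
Let $g$ be any invariant metric on $\sG/\sK$. Since $P\in\cC$, the formula
\[
|V|_{\check g}=\min_{U\in\tf}|V+U|_g,\qquad V\in\n,
\]
defines an invariant metric $\check g=Q(\check P\cdot,\cdot)$ on the closed manifold $\sG/\sL$. The (local) projection $\sG/\sK\to\sG/\sL$ is then a Riemannian submersion. All eigenvalues of $\check P$ are at least $x_1$. As the dual of a quotient norm is the restriction of the dual norm, we also have
\begin{equation}\label{eq:dual}
Q(\check P^{-1}V,V)=Q((P|_\m)^{-1}V,V)\qquad\text{for }V\in\n .
\end{equation}

\begin{proposition}\label{prop:base}
If $\Ric(g)\ge g$, then $\Ric(\check g)\ge\check g$ and $\det\check P\le(2n)^b$.
\end{proposition}
\begin{proof}
Each $U\in\tf$ defines a $\sG$-invariant vector field on $\sG/\sK$. It has constant length, and it is a Killing field because $\ad U$ commutes with $P$. Its integral curves are therefore geodesics, so the fibres are totally geodesic. By O'Neill's formula \cite[Prop.~9.36]{Bes08}, $\Ric(\check g)$ is at least the horizontal part of $\Ric(g)$. This proves the first claim. Bishop's theorem and Lemma~\ref{lem:volume} now give $\det\check P\le4(b-1)^b\le(2n)^b$.
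\end{proof}

\begin{proposition}\label{prop:upper}
If $g$ is $\Lambda$-pinched, then $3x_n\le(D/x_1)^{3n+3}$.
\end{proposition}
\begin{proof}
Put $\check x=(D/x_1)^n$. By Proposition~\ref{prop:base} and \eqref{eq:half}, all eigenvalues of $\check P$ are at most $\check x$. Let $\m'$ be the orthogonal complement of $\m_0$ in $\m$. Both spaces are $P$-invariant, so we may assume that each $e_j$ lies in one of them. Since $\m'\subseteq\n$ is $g$-orthogonal to $\tf$, we have $g=\check g\le\check xQ$ on $\m'$.\smallskip

Let $X\in\tf$ with $|X|=1$, and put $\mu=g(X,X)$. By Lemma~\ref{lem:toral}, $\ad X$ vanishes on $\kk\oplus\m_0$. Computing the Hilbert--Schmidt products of $\ad X$ with itself and with $\ad PX$, we find
\[
\sum_{e_j,e_k\in\m'}Q([e_j,e_k],X)^2=1,\qquad \sum_{e_j,e_k\in\m'}Q([e_j,e_k],X)\,Q([e_j,e_k],PX)=\mu .
\]
As $\ad X$ is $g$-skew on $\m$, the first two terms of \eqref{eq:besse} cancel. The Cauchy--Schwarz inequality then gives $\Lambda\mu\ge\Ric(X,X)\ge\mu^2/(4\check x^2)$. Thus $g\le4\Lambda\check x^2Q$ on $\tf$.\smallskip

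Finally, choose $U\in\tf$ with $|e_n-U|_g^2\le\check x$. Then $|U|\le1+\sqrt{\check x/x_1}\le2\sqrt{\check x/x_1}$, and so
\[
\sqrt{x_n}\le\sqrt{\check x}+|U|_g\le5\sqrt{\Lambda\check x^3/x_1}.
\]
Since $\Lambda\le D/4$ and $D/x_1\ge8$, we obtain $3x_n\le19(D/x_1)^{3n+1}\le(D/x_1)^{3n+3}$.
\end{proof}

\section{Uniform estimates and compactness}\label{sec:estimates}
The main step is a lower bound for $x_1$ that depends on $x_n$ only through its logarithm (Proposition~\ref{prop:lower}). Together with Proposition~\ref{prop:upper}, it bounds both eigenvalues.

\subsection{Weighted traces of the Ricci tensor}
For any function $f$ on $(0,\infty)$, equation \eqref{eq:ricci} gives
\begin{equation}\label{eq:trace}
\sum_if(x_i)r_i=\sum_i\frac{f(x_i)\kappa_i}{x_i}+\frac12\sum_{i<j<k}c_{ijk}^2\,F_f(x_i,x_j,x_k),
\end{equation}
where $F_f(x,y,z)=f(x)\rho(x;y,z)+f(y)\rho(y;x,z)+f(z)\rho(z;x,y)$.

\begin{lemma}\label{lem:triple}
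Let $f$ be non-negative and non-decreasing, and let $0<x\le y\le z$. Then
\[
F_f(x,y,z)\ge\frac{2f(y)}y+\frac{S}{xyz},\qquad S:=\big(f(z)-f(y)\big)(z^2-y^2)-f(x)(z-y)^2 .
\]
\end{lemma}
\begin{proof}
Abbreviate the three values of $\rho$ by $\rho_x,\rho_y,\rho_z$. Then $F_f=(f(z)-f(y))\rho_z+f(y)(\rho_y+\rho_z)+f(x)\rho_x$, and
\[
\rho_z\ge\frac{z^2-y^2}{xyz},\qquad \rho_y+\rho_z=\frac{2(y+z-x)}{yz}\ge\frac2y,\qquad \rho_x\ge-\frac{(z-y)^2}{xyz}.\qedhere
\]
\end{proof}

We now choose the weight. It matters later that the exponent below is less than $1/3$.

\begin{lemma}\label{lem:weight}
Let $f(s)=s^{1/4}$ for $s\le1$ and $f(s)=1+\log s$ for $s\ge1$. For $0<x\le y\le z$,
\[
F_f(x,y,z)\ge\frac{f(y)}{2y}-3f(x).
\]
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:triple}. If $f(z)\ge f(x)+f(y)$, then $S\ge0$ and we are done. So assume that $f(z)<f(x)+f(y)$.\smallskip

\noindent\emph{Case 1: $x\ge1$.} Here $\log(z/y)<1+\log x$, so $z<3xy$. Hence $S/(xyz)\ge-f(x)z/(xy)\ge-3f(x)$.\smallskip

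\noindent\emph{Case 2: $x\le1\le y$.} Here $f(x)\le1$ and $f(z)-f(y)=\log(z/y)\ge(z-y)/(z+y)$, so $S\ge0$.\smallskip

\noindent\emph{Case 3: $y\le1$.} Here $f(z)<2f(y)\le2$, so $\log z<1$. On this range $f(z)\ge z^{1/4}$, and therefore $z<16y$. It suffices to prove
\[
x^{1/4}(z-y)^2\le(z^{1/4}-y^{1/4})(z^2-y^2)+\tfrac32\,xz\,y^{1/4}.
\]
By homogeneity we may take $y=1$ and $z=u^4$ with $1\le u\le2$. Put $m=(z+1)/u^2$. The inequality of arithmetic and geometric means, applied to $m/3,\,m/3,\,m/3,\,27x/m^3$, gives
\[
x^{1/4}(z-1)^2\le\frac m4(z-1)^2+\frac{27x}{4m^3}(z-1)^2 .
\]
We have $(u+1)(u^2+1)-4u^2=(u-1)(u^2-2u-1)\le0$, so $z-1\le4u^2(u-1)$. The first term on the right is thus at most $(u-1)(z^2-1)$. Next, $(z-1)^2=z(m^2-4)$. The polynomial $2m^3-9m^2+36$ has minimum $9$ on $m>0$, so $9(m^2-4)\le2m^3$. The second term is thus at most $\frac32xz$.
\end{proof}

Define
\[
\Psi=\sum_i\frac{\kappa_i}{x_i}+\sum_{i<j<k}\frac{c_{ijk}^2}{x_j},\qquad \beta=\max\{1,\,1+\log x_n\}.
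\]

\begin{proposition}\label{prop:psi}
If $g$ is $\Lambda$-pinched, then $\Psi\le5n\Lambda\beta\,x_1^{-1/4}$. Moreover, for $i<j$ and every unit vector $Z\in\kk$,
\begin{equation}\label{eq:brackets}
|[e_i,e_j]|^2\le\Psi x_j,\qquad |[Z,e_l]|^2\le\Psi x_l\quad(1\le l\le n).
\end{equation}
\end{proposition}
\begin{proof}
Take $f$ as in Lemma~\ref{lem:weight}. By \eqref{eq:half} we have $x_1^{1/4}\le f(x_i)\le\beta$ for all $i$. Then \eqref{eq:trace} and \eqref{eq:killing} give
\[
n\Lambda\beta\ge\sum_if(x_i)r_i\ge\tfrac14x_1^{1/4}\Psi-\tfrac14n\beta,
\]
which is the first claim. For $i<j$ we have $|[e_i,e_j]|^2\le\kappa_i+\sum_lc_{ijl}^2$, and the middle one of three distinct indices $i,j,l$ is at most $j$. This gives the first inequality in \eqref{eq:brackets}. The second follows from $|[Z,e_l]|^2\le\kappa_l$.
\end{proof}

\subsection{The smallest eigenvalue}
The next lemma says that if three vectors commute up to an error $\delta$, then their bracket constant is of order at most $\delta^{3/2}$.

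\begin{lemma}\label{lem:commutator}
For all $X,Y,Z\in\g$,
\[
Q([X,Y],Z)^2\le4N^{3/2}\,|[X,Y]|\;|[Y,Z]|\;|[Z,X]| .
\]
\end{lemma}
\begin{proof}
Consider $A=\ad X$, $B=\ad Y$ and the Hermitian operator $H=\mathrm i\ad Z$ on $\g\otimes\mathbb C$. Then $|Q([X,Y],Z)|=|\tr(H[A,B])|$. Choose a unitary basis in which $H=\diag(\lambda_1,\dots,\lambda_N)$ with $\lambda_1\le\dots\le\lambda_N$.

Given $\varepsilon>0$, we close the small gaps in the spectrum. Let $H_0=\diag(\mu_1,\dots,\mu_N)$, where $\mu_1=\lambda_1$ and
\[
\mu_{j+1}-\mu_j=\begin{cases}\lambda_{j+1}-\lambda_j&\text{if }\lambda_{j+1}-\lambda_j>\varepsilon,\\0&\text{otherwise.}\end{cases}
\]
Then $|\lambda_j-\mu_j|\le N\varepsilon$, so
\[
|\tr((H-H_0)[A,B])|\le N^{3/2}\varepsilon\,|[X,Y]| .
\]
Moreover $|\mu_j-\mu_k|\le|\lambda_j-\lambda_k|$, and $\mu_j=\mu_k$ unless $|\lambda_j-\lambda_k|>\varepsilon$. Hence $|\mu_j-\mu_k|\le(\lambda_j-\lambda_k)^2/\varepsilon$, and by Cauchy--Schwarz
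\[
|\tr(H_0[A,B])|=\Big|\sum_{j,k}(\mu_j-\mu_k)A_{jk}B_{kj}\Big|\le\frac{\|[H,A]\|\,\|[H,B]\|}{\varepsilon}=\frac{|[Z,X]|\,|[Y,Z]|}{\varepsilon}.
\]
Add the two estimates and take the infimum over $\varepsilon$.
\end{proof}

\begin{proposition}\label{prop:lower}
If $g$ is $\Lambda$-pinched, then $x_1\ge(2n)^{-52}(\Lambda\beta)^{-12}$.
\end{proposition}
\begin{proof}
By \eqref{eq:ricci},
\begin{equation}\label{eq:r1}
1\le r_1\le\frac{\kappa_1}{x_1}+\frac12\sum_{1<j<k}c_{1jk}^2\frac{x_1}{x_jx_k}.
\end{equation}
For $1<j<k$, Lemma~\ref{lem:commutator} and \eqref{eq:brackets} give $c_{1jk}^2\le4n^3\Psi^{3/2}x_j^{1/2}x_k$. There are fewer than $n^2/2$ such pairs, so the second term on the right of \eqref{eq:r1} is at most $n^5\Psi^{3/2}x_1^{1/2}$.

If $[e_1,e_j]_\kk\ne0$, then $x_j=x_1$. Let $Z$ be the unit vector in the direction of $[e_1,e_j]_\kk$. Applied to $e_1,e_j,Z$, the same two results give
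\[
|[e_1,e_j]_\kk|^2=Q([e_1,e_j],Z)^2\le4n^3(\Psi x_1)^{3/2}.
\]
Hence $\kappa_1/x_1\le4n^4\Psi^{3/2}x_1^{1/2}$. As $n\ge2$, inequality \eqref{eq:r1} becomes $1\le3n^5\Psi^{3/2}x_1^{1/2}$. Squaring and using Proposition~\ref{prop:psi}, we conclude that
\[
1\le9n^{10}(5n\Lambda\beta)^3\,x_1^{1/4}\le(2n)^{13}(\Lambda\beta)^3\,x_1^{1/4}.\qedhere
\]
\end{proof}

No comparison geometry has been used in this section so far, and none is needed for the Palais--Smale condition.

\begin{proof}[Proof of Corollary~\ref{cor:PS}]
Since the fundamental group is finite, the semisimple part of the transitive group is still transitive. We may therefore assume that $\sG$ is semisimple. After multiplying all $g_i$ by the same constant, their Ricci eigenvalues tend to $2$, so $g_i$ is $3$-pinched for large $i$. The product $x_1\cdots x_n$ does not depend on $i$. By Proposition~\ref{prop:lower},
\[
x_n\le C\,x_1^{-(n-1)}\le C'\beta^{12(n-1)},
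\]
with constants independent of $i$. As $\beta$ grows only logarithmically in $x_n$, it follows that $x_n$ is bounded. Then $x_1$ is bounded away from zero, and a subsequence converges.
\end{proof}

\subsection{The largest eigenvalue for simple groups}
Proposition~\ref{prop:base} bounds only a product of eigenvalues. For simple groups the following result turns it into a much better bound on $x_n$.

\begin{proposition}\label{prop:many}
Let $\sG$ be simple and let $g$ be $\Lambda$-pinched, with $x_n\ge(20n)^{60\Lambda}$. Then $x_i>x_n^{2/3}$ for at least $2N/3$ indices $i$.
\end{proposition}
\begin{proof}
Put $T=x_n^{2/3}$, $\delta=x_n^{-1/3}$ and $\alpha=1/(20\Lambda)$, and define
\[
\psi(s)=\big(\max\{s,T\}/x_n\big)^\alpha,\qquad \theta=\psi(0),\qquad f=\psi^2-\theta^2 .
\]
Then $1/T\le\delta=x_n/T^2$. The assumption on $x_n$ gives $\theta\le1/(20n)$ and $\delta\le1/(30n)$. The symmetric endomorphism $v=\psi(P)$ belongs to $\cC$. Its eigenvalues are $\theta$ on $\kk$ and $\psi_i=\psi(x_i)\in[\theta,1]$ on $e_i$. Since $\psi_n=1$, we have $\|v\|\ge1$.\smallskip

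Consider the map $\sG/\sL\to\End(\g)$, $a\sL\mapsto\Ad(a)v\Ad(a)^{-1}$. Its mean value is symmetric and $\Ad(\sG)$-invariant, so it is the scalar $(\tr v)/N$ because $\g$ is simple. Its energy density is constant and can be computed on $\sG/\sK$. By Proposition~\ref{prop:base} and the Lichnerowicz estimate,
\begin{equation}\label{eq:poincare}
\|v\|^2-\frac{(\tr v)^2}N\le E:=\sum_i\frac{\|[\ad e_i,v]\|^2}{x_i}.
\end{equation}
Expanding in the eigenbasis, we find
\[
E=2\sum_i\frac{\kappa_i(\psi_i-\theta)^2}{x_i}+2\sum_{i<j<k}c_{ijk}^2\left[\frac{(\psi_k-\psi_j)^2}{x_i}+\frac{(\psi_k-\psi_i)^2}{x_j}+\frac{(\psi_j-\psi_i)^2}{x_k}\right].
\]
Only indices with $x_i>T$ contribute to the first term, which is therefore at most $n\delta$. If $x_j\le T$, then $\psi_i=\psi_j$ and the bracket is at most $2(\psi_k-\psi_j)^2/x_i$. If $x_j>T$, then its last two summands are each at most $\delta$. With \eqref{eq:killing} this gives
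\[
E\le4E_0+2n\delta,\qquad E_0:=\sum_{i<j<k}c_{ijk}^2\frac{(\psi_k-\psi_j)^2}{x_i}.
\]

We estimate $E_0$ by a weighted trace. For $0<x\le y\le z\le x_n$,
\[
\frac{\psi(z)-\psi(y)}{\psi(z)+\psi(y)}\le\frac12\log\frac{\psi(z)}{\psi(y)}\le\frac\alpha2\log\frac zy\le\frac\alpha4\cdot\frac{z^2-y^2}{yz}.
\]
Also $f(x)=0$ unless $x>T$, so $f(x)(z-y)^2/(xyz)\le x_n/T^2=\delta$. Lemma~\ref{lem:triple} now yields
\[
F_f(x,y,z)\ge\frac4\alpha\cdot\frac{(\psi(z)-\psi(y))^2}{x}-\delta .
\]
By \eqref{eq:trace} we obtain $\Lambda\|v\|^2\ge\sum_if(x_i)r_i\ge2E_0/\alpha-n\delta/12$. Therefore
\[
E\le2\alpha\Lambda\|v\|^2+3n\delta\le\tfrac15\|v\|^2,
\]
and \eqref{eq:poincare} gives $\tr v\ge\sqrt{4N/5}\,\|v\|$.

Let $\nu$ be the number of indices with $x_i>T$. Since $\sqrt N\le n$ and $\|v\|\ge1$,
\[
\tr v\le\sqrt\nu\,\|v\|+N\theta\le\big(\sqrt\nu+\sqrt N/20\big)\|v\| .
\]
Thus $\nu/N\ge(\sqrt{4/5}-1/20)^2>2/3$.
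\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
Proposition~\ref{prop:lower} gives $D/x_1\le D^{53}\beta^{12}$. Since $3n+3\le9n/2\le9D/4$, Proposition~\ref{prop:upper} implies
\[
\beta\le(3n+3)\log(D/x_1)\le\tfrac94D\,(53\log D+12\log\beta).
\]
If $\beta>D^6$, this gives $\beta^{5/6}\le47\log\beta$, which is false for $\beta\ge4^6$. Hence $\beta\le D^6$ and $x_1\ge D^{-124}$. By Proposition~\ref{prop:upper} again, $x_n\le D^{125(3n+3)}\le D^{600n}$.\smallskip

Now let $\sG$ be simple. If $x_n<(20n)^{60\Lambda}$, then $x_n\le D^{180\Lambda}$ and we are done. Otherwise Proposition~\ref{prop:many} applies. As $\tf$ is abelian, $\dim\tf\le\rank\g\le N/3$. The span of the $e_i$ with $x_i>T=x_n^{2/3}$ therefore meets $\n$ in a subspace of dimension at least $N/3$. By \eqref{eq:dual} and the min-max principle, at least $N/3$ eigenvalues of $\check P$ exceed $T$. The others are at least $x_1$, and $x_1<1<T$. Proposition~\ref{prop:base} gives
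\[
T^{N/3}x_1^N\le\det\check P\le(2n)^N .
\]
Thus $T\le D^{375}$, and $x_n=T^{3/2}\le D^{563}\le D^{600\Lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $\Pi_i$ be the orthogonal projection onto $\kk_i$. By Theorem~\ref{thm:bounds} there is a constant $C=C(n)$ with
\[
C^{-1}(\mathrm{Id}-\Pi_i)\le P_i\le C(\mathrm{Id}-\Pi_i).
\]
Along a subsequence, $\Pi_i\to\Pi_\infty$ and $P_i\to P_\infty$. The image $\kk_\infty$ of $\Pi_\infty$ is a subalgebra of codimension $n$, and $P_\infty$ commutes with $\ad\kk_\infty$. The two inequalities persist in the limit, so $P_\infty$ defines an invariant metric on $\sG/\sK_\infty$. By \eqref{eq:besse}, the Ricci tensor is a polynomial expression in $\Pi$, $P$ and $(P+\Pi)^{-1}$. Hence the Einstein equation passes to the limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:semialg}]
Every invariant Einstein metric can be scaled so that $\Ric(g)=g$. The set of pairs $(\tilde\af,P)$ such that $P$ solves this equation for $\kk=\h\oplus\tilde\af$ is semialgebraic, by the description of the Ricci tensor in the preceding proof. It is compact by Theorem~\ref{thm:compact}. Its projection to $\Gr_d(\af)$ is therefore compact, and it is semialgebraic by the Tarski--Seidenberg theorem.
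\end{proof}

\section{Existence depends on the slope}\label{sec:slope}
In this section we solve the Einstein equation on the spaces \eqref{eq:family}. Here $\sG=\SU(5)\times\SU(2)$ and $\sH=\SO(3)\times\SU(2)\subseteq\SU(5)$, and $\af$ is spanned by $Z_1$ and $Z_2$. The base $\sG/\sH\sA$ is the product of $S^2$ and a space with two isotropy summands. On spaces of the latter kind, existence is decided by the sign of a discriminant \cite{WZ86}. We have chosen one that lies so close to the borderline that the curvature of a circle bundle can change this sign.\smallskip

The isotropy representation of $M_{p,q}$ splits as
\[
\m=\n_0\oplus\n_1\oplus\n_2\oplus\n_3,
\]
with summands of dimensions $d_0=1$, $d_1=5$, $d_2=12$ and $d_3=2$. Here $\n_0$ is the complement of $pZ_1+qZ_2$ in $\af$, and $\n_1$ is the complement of $\mathfrak{so}(3)$ in $\su(3)$. The summand $\n_2$ is the off-diagonal block of $\su(5)$, and $\n_3$ is the complement of $Z_2$ in the second factor of $\g$.

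\begin{lemma}\label{lem:diagonal}
If $q\ne0$, then every invariant metric on $M_{p,q}$ has the form
\begin{equation}\label{eq:diagonal}
g=u_0\,Q|_{\n_0}+u_1\,Q|_{\n_1}+u_2\,Q|_{\n_2}+u_3\,Q|_{\n_3}.
\end{equation}
In particular, $M_{p,q}$ is of submersion type.
\end{lemma}
\begin{proof}
The module $\n_1$ is the irreducible five-dimensional representation of $\SO(3)$. The module $\n_2$ is the real representation underlying the irreducible complex $\sH$-module $\mathbb C^3\otimes\mathbb C^2$. The latter is of quaternionic type, so $\n_2$ is irreducible. If $q\ne0$, the circle acts irreducibly on $\n_3$. The four summands have different dimensions, so Schur's lemma gives \eqref{eq:diagonal}. All such metrics are $\Ad(\sH\sA)$-invariant.
\end{proof}

Since $|Z_1|^2=300$ and $|Z_2|^2=8$, the $\su(5)$-component of a unit vector in $\n_0$ has squared length
\[
s=\frac{2q^2}{75p^2+2q^2}.
\]

\begin{lemma}\label{lem:system}
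For any $(p,q)$, the metric \eqref{eq:diagonal} satisfies $\Ric(g)=g$ if and only if
\begin{equation}\label{eq:system}
\begin{aligned}
\frac{su_0}{4u_2^2}+\frac{(1-s)u_0}{4u_3^2}&=1,&\qquad \frac3{10u_1}+\frac{u_1}{10u_2^2}&=1,\\
\frac1{2u_2}-\frac{2u_1+su_0}{24u_2^2}&=1,&\qquad \frac1{2u_3}-\frac{(1-s)u_0}{4u_3^2}&=1 .
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
The Ricci tensor is $\Ad(\sH\sA)$-invariant, hence also of the form \eqref{eq:diagonal}. Let $[ijk]$ denote the sum of $Q([X,Y],Z)^2$ over orthonormal bases of $\n_i,\n_j,\n_k$. By \eqref{eq:besse}, the Ricci eigenvalue on $\n_i$ is
\[
\frac1{2u_i}+\frac1{4d_i}\sum_{j,k}[ijk]\Big(\frac{u_i}{u_ju_k}-\frac{2u_k}{u_iu_j}\Big).
\]
The pairs $(\su(3),\mathfrak{so}(3))$ and $(\su(5),\mathfrak s(\mathfrak u(3)\oplus\mathfrak u(2)))$ are symmetric, and $\af$ commutes with $\n_1$. Up to permutation, the only constants that can be non-zero are therefore $[022]$, $[033]$ and $[122]$. From $\|\ad X\|=|X|$ we get $[022]=s$ and $[033]=1-s$. The Killing form of $\su(3)$ is $3/5$ times the restriction of that of $\su(5)$, so $[122]=5(1-\frac35)=2$. Substituting these values gives the left-hand sides of \eqref{eq:system}.
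\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
The first assertion is Lemma~\ref{lem:diagonal}. To solve \eqref{eq:system}, put $\lambda=u_1/u_2$ and $\tau=su_0/(4u_2^2)$. The second and third equations become
\[
u_2=\frac{3+\lambda^2}{10\lambda},\qquad \tau=\frac{6-\lambda}{2u_2}-6=\frac{30\lambda-11\lambda^2-18}{3+\lambda^2}.
\]
The condition $\tau\ge0$ says that $\lambda$ lies in the interval
\[
J=\Big[\frac{15-3\sqrt3}{11},\frac{15+3\sqrt3}{11}\Big]\subseteq(0,\infty).
\]
Moreover, $1-\tau=3(4\lambda^2-10\lambda+7)/(3+\lambda^2)$ is positive for all $\lambda$. The first and fourth equations, together with the definition of $\tau$, are equivalent to
\[
u_3=\frac1{2(2-\tau)},\qquad su_0=4\tau u_2^2,\qquad (1-s)u_0=4(1-\tau)u_3^2 .
\]
Thus each $\lambda\in J$ determines positive numbers $u_0,\dots,u_3$ and a value $s\in[0,1)$ solving \eqref{eq:system}, and every positive solution arises in this way. In particular, there is no solution if $p=0$.

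For $p\ne0$ we have $s/(1-s)=2q^2/(75p^2)$. The value of $s$ determined by $\lambda$ agrees with this one precisely when
\begin{equation}\label{eq:R}
\frac{q^2}{p^2}=\frac{75\,\tau u_2^2}{2(1-\tau)u_3^2}=R(\lambda):=\frac{(30\lambda-11\lambda^2-18)(13\lambda^2-30\lambda+24)^2}{2\lambda^2(4\lambda^2-10\lambda+7)}.
\end{equation}
The function $R$ is continuous and non-negative on $J$. It vanishes at the endpoints, and $R(1)=49/2$. Hence $R(J)=[0,\sigma^2]$, where $\sigma:=(\max_JR)^{1/2}$ is positive and finite. So \eqref{eq:system} has a positive solution if and only if $|q|\le\sigma|p|$.

If this inequality holds, Lemma~\ref{lem:system} provides an Einstein metric. If it fails, then $q\ne0$. By Lemma~\ref{lem:diagonal}, any invariant Einstein metric would then, after scaling, give a positive solution of \eqref{eq:system}. Hence none exists.
\end{proof}

\begin{thebibliography}{KWZ26}
\bibitem[Bes08]{Bes08} {\sc A. L. Besse}, {\em Einstein manifolds}, Classics in Mathematics, Springer, Berlin, 2008.

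\bibitem[B\"oh04]{Boh04} {\sc C. B\"ohm}, {\em Homogeneous Einstein metrics and simplicial complexes}, J. Differential Geom. {\bf 67} (2004), 79--165.

\bibitem[B\"oh05]{Boh05} {\sc C. B\"ohm}, {\em Non-existence of homogeneous Einstein metrics}, Comment. Math. Helv. {\bf 80} (2005), 123--146.

\bibitem[BK23]{BK23} {\sc C. B\"ohm, M. M. Kerr}, {\em Homogeneous Einstein metrics and butterflies}, Ann. Global Anal. Geom. {\bf 63} (2023), Paper No. 29.

\bibitem[BLS19]{BLS19} {\sc C. B\"ohm, R. Lafuente, M. Simon}, {\em Optimal curvature estimates for homogeneous Ricci flows}, Int. Math. Res. Not. IMRN (2019), no. 14, 4431--4468.

\bibitem[BWZ04]{BWZ04} {\sc C. B\"ohm, M. Wang, W. Ziller}, {\em A variational approach for compact homogeneous Einstein manifolds}, Geom. Funct. Anal. {\bf 14} (2004), 681--733.

\bibitem[Cha06]{Cha06} {\sc I. Chavel}, {\em Riemannian geometry: a modern introduction}, 2nd ed., Cambridge University Press, 2006.

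\bibitem[Fan26]{Fan26} {\sc H. Fang}, {\em Einstein metrics and quantum control on symmetric tensor product quotients}, preprint, {\tt arXiv:2610.38340}.

\bibitem[GHL04]{GHL04} {\sc S. Gallot, D. Hulin, J. Lafontaine}, {\em Riemannian geometry}, 3rd ed., Springer, Berlin, 2004.

\bibitem[Gra12]{Gra12} {\sc M. M. Graev}, {\em On the compactness of the set of invariant Einstein metrics}, {\tt arXiv:1207.3034}.

\bibitem[KPS26]{KPS26} {\sc A. M. Krishnan, F. Pediconi, S. Sbiti}, {\em Toral symmetries of collapsed ancient solutions to the homogeneous Ricci flow}, J. Lond. Math. Soc. (2) {\bf 113} (2026), Paper No. e70513.

\bibitem[KWZ26]{KWZ26} {\sc A. M. Krishnan, V. P. N. Wolff, M. Zarei}, {\em Precompactness for homogeneous Einstein metrics on torus bundles}, preprint, {\tt arXiv:2606.27329}.

\bibitem[Ped19]{Ped19} {\sc F. Pediconi}, {\em Diverging sequences of unit volume invariant metrics with bounded curvature}, Ann. Global Anal. Geom. {\bf 56} (2019), 519--553.

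\bibitem[Ped20]{Ped20} {\sc F. Pediconi}, {\em A local version of the Myers--Steenrod theorem}, Bull. Lond. Math. Soc. {\bf 52} (2020), 871--884.

\bibitem[WZ86]{WZ86} {\sc M. Wang, W. Ziller}, {\em Existence and non-existence of homogeneous Einstein metrics}, Invent. Math. {\bf 84} (1986), 177--194.
\end{thebibliography}
\end{document}
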